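# Time-asymptotic stability of weak Riemann solutions for general viscous and relaxation systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider general one-dimensional systems with partial viscosity, relaxation, or both, under the Kawashima–Shizuta structural conditions. We prove that weak Riemann solutions made of shocks, rarefactions and straight contact discontinuities are time-asymptotically stable under small $H^2$ perturbations. The waves may lie in any characteristic families, in any combination, and their strengths need not be comparable. No convex entropy, zero-mass condition or spatial localization is assumed.

## 1. The result

Consider, near a state $U_*=(u_*,v_*)$, the system with smooth coefficients
$$\mathcal P(U):=U_t+F(U)_x-(B(U)U_x)_x-Q(U)=0,\qquad U=(u,v)\in\mathbb R^n\times\mathbb R^{n'},\quad Q=(0,q).\tag{1.1}$$
Viscous conservation laws correspond to $n'=0$, and relaxation systems to $B=0$. Superscripts $u,v$ denote the first $n$ and last $n'$ rows. A star denotes evaluation at $U_*$.

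**(H1)** $q(U_*)=0$, and the eigenvalues of $q_v^*$ have negative real parts. The equilibria are then $M(u)=(u,h(u))$. For $f=F^u\circ M$, the matrix $Df(u_*)$ has distinct real eigenvalues.

**(H2)** In suitable local coordinates $Z(U)=(Z^I,Z^{II})$, the system reads
$$A^0(Z)Z_t+A^1(Z)Z_x=\hat B(Z)Z_{xx}+\hat g(Z)[Z_x,Z_x]+\hat Q(Z).$$
Here $A^0>0$ is symmetric and block diagonal, $A^1$ is symmetric, $\hat B=\operatorname{diag}(0,b)$ with $b>0$ symmetric, $\hat g^I=0$, and $\hat L=-D\hat Q_*\ge0$ is symmetric. Either block may be empty.

**(H3)** No eigenvector of $(A^0_*)^{-1}A^1_*$ lies in $\ker\hat B_*\cap\ker\hat L$.

Let $\lambda_1<\dots<\lambda_n$ be the eigenvalues of $Df$, with dual eigenvectors $l_j,r_j$. We normalize $\nabla\lambda_j\cdot r_j\equiv1$ if the field is genuinely nonlinear at $u_*$, and $|r_j|\equiv1$ otherwise. The Chapman–Enskog coefficients, evaluated at $M(u)$, are
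$$\Gamma=q_v^{-1}\big(D(F^v\circ M)-Dh\,Df\big),\qquad \mathcal B=B^uDM-F^u_v\Gamma,\qquad \beta_j=l_j\mathcal Br_j .$$

Take a Riemann solution of $u_t+f(u)_x=0$ with consecutive states $u^0,\dots,u^n$. Its $i$-th wave is either absent, in which case nothing is assumed about that field, or of one of the following types.

* $i\in\mathcal S$: a Lax shock of speed $\sigma_i$. The field is genuinely nonlinear at $u_*$, and the $(I,I)$ block of $A^1_*-\lambda_i^*A^0_*$ is invertible. The last condition is the usual nondegeneracy of the profile equation.
* $i\in\mathcal R$: a rarefaction $u_i^r(x/t)$. The field is genuinely nonlinear at $u_*$.
* $i\in\mathcal C$: a *straight* contact discontinuity of speed $\sigma_i$. The field is linearly degenerate near $u_*$, and the integral curve joining $u^{i-1}$ to $u^i$ is a line segment. We parametrize it by arclength as $\gamma_i(\theta)$, $0\le\theta\le d_i$.

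The corresponding dissipative waves are
$$U_i^\infty=\begin{cases}U_i^{\rm sh}(x-\sigma_it-X_i(t)),&i\in\mathcal S,\\ M(u_i^r(x/t)),&i\in\mathcal R,\\ M\circ\gamma_i\circ\Theta_i\big((x-\sigma_it)/\sqrt{1+t}\big),&i\in\mathcal C.\end{cases}$$
Here $U_i^{\rm sh}$ is the travelling wave of Lemma 1, and $\Theta_i$ solves
$$-\tfrac{\xi}{2}\Theta_i'=\big(\beta_i(\gamma_i(\Theta_i))\Theta_i'\big)',\qquad \Theta_i(-\infty)=0,\quad\Theta_i(+\infty)=d_i.\tag{1.2}$$
Sums over waves omit the absent ones.

**Theorem.** *Assume (H1)–(H3). There is $\varepsilon_0>0$, depending only on the system and $U_*$, with the following property. Let $0<\varepsilon\le\varepsilon_0$, take a Riemann solution as above with $\max_i|u^i-u_*|\le\varepsilon^8$, and suppose*
$$\|U_0-M(u^0)\|_{L^2(\mathbb R_-)}+\|U_0-M(u^n)\|_{L^2(\mathbb R_+)}+\|\partial_xU_0\|_{H^1}\le\varepsilon^2 .$$
*Then (1.1) has a unique global strong solution with data $U_0$. There are $C^1$ shifts with $\dot X_i(t)\to0$ such that*
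$$\lim_{t\to\infty}\ \sup_x\Big|U(x,t)-M(u^0)-\sum_i\big(U_i^\infty(x,t)-M(u^{i-1})\big)\Big|=0.\tag{1.3}$$
*Moreover, $\sup_t\|U-\bar U\|_{H^2}\le\varepsilon$ for the smooth composite wave $\bar U$ in (2.6).*

In particular, if all fields are genuinely nonlinear with nondegenerate profile equations, then every sufficiently weak Riemann solution is stable. We do not treat curved contacts, such as Alfvén discontinuities. We claim neither decay rates nor convergence of the shifts.

### Previous results and what is new

For general systems and localized perturbations, stability is known for shocks [Li, Go, SX, MZ, LZ], rarefactions [SZ], contacts [LX], and certain shock–contact patterns [Ze, Zh].

The combination of a shock and a rarefaction was posed as a problem by Matsumura and Nishihara [MN]. Kang, Vasseur and Wang solved it for the Navier–Stokes and Navier–Stokes–Fourier equations by $a$-contraction with shifts [KVW1, KVW2]. Other particular models followed [GH, GLWX, HK]. The strongest results of this type that we know for general systems are the following.

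* Meng [Me] treats a 1-shock together with an $n$-shock or an $n$-rarefaction, also for planar waves in several dimensions. As the companion paper of Kwon, Meng and Vasseur [KMV] explains, this approach uses a convex entropy and positive definite viscosity, and it requires extremal families.
* He, Huang, Liu and Xu [HHLX] treat a single rarefaction of any family for $u_t+f(u)_x=u_{xx}$, with decay rates.

In one dimension, our theorem removes the restrictions to extremal families, to at most two waves, and to full viscosity. It also includes straight contacts and general relaxation. To our knowledge, it is new in each of the following cases.

1. **Artificial viscosity.** For $u_t+f(u)_x=u_{xx}$ with any strictly hyperbolic $f$, take $A^0=\hat B=\sum_j l_j^Tl_j$.
2. **Jin–Xin systems.** For $u_t+v_x=0$, $v_t+a^2u_x=f(u)-v$ with $a>\max|\lambda_j^*|$, put $P=\sum_j(l_j^*)^Tl_j^*$ and take
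$$A^0=\begin{pmatrix}a^2P&-PDf_*\\-PDf_*&P\end{pmatrix}.$$
3. **Magnetohydrodynamics.** Consider coplanar viscous, resistive, heat-conducting flow of an ideal polytropic gas, with nonzero normal and transverse magnetic field. Conditions (H2) and (H3) are classical [Ka], with $Z^I$ the density. The fast and slow fields are genuinely nonlinear, and their speeds differ from the fluid velocity. Along the contact, the conserved variables are affine in the density. Hence all weak five-wave Riemann solutions are covered, including those with slow shocks.

### Method

Our starting point is the idea of Guan and Hu [GH] for the relaxed Navier–Stokes equations. There the basic dissipation lacks the gradient term that the shift method needs. They borrow this term and recover it from higher-order and cross estimates.

We make this recovery sharp. Second derivatives turn out to be smaller than the perturbation itself (§4). Modulo such terms, corrected characteristic modes solve scalar parabolic equations with exactly the viscosities $\beta_j^*$ that shape the shock profiles (§5).

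We replace the weight $a$ by an interaction functional of Glimm–Bony type [Gl, Bo, BB], which works in every family (§6). Its use on squared characteristic modes to control cubic terms appears in [HHLX]. Contacts require a shift, a nonlocal corrector, and a version of the heat-kernel estimate of [HLM].

**Notation.** Put
$$\delta=\varepsilon^8,\qquad s=\sqrt{1+t},\qquad \mu(t)=\frac{\delta}{1+\delta t}.$$
Then $\|\mu\|_{L^{4/3}}\lesssim\varepsilon^2$ and $\|\mu\|_{L^2}\lesssim\varepsilon^4$. Implicit constants depend only on the system and $U_*$. Replacing $v$ by $v-Dh_*u$, we assume $Dh_*=0$, so that $DQ_*=\operatorname{diag}(0,q_v^*)$. This leaves $f$, $\Gamma$ and $\mathcal B$ unchanged.

## 2. The waves

By [SK, Theorem 1.1], (H2) and (H3) have two consequences.

* There is a constant matrix $K$ such that $KA^0_*$ is skew-symmetric and $\operatorname{sym}(KA^1_*)+\hat B_*+\hat L>0$.
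* For real $\xi$, the eigenvalues of $-i\xi DF_*-\xi^2B_*+DQ_*$ have real part at most $-c\xi^2/(1+\xi^2)$.

For small $\kappa$, taking a Schur complement gives
$$\begin{aligned}\Delta(\kappa,\sigma)&:=\det\big(\kappa^2B_*-\kappa(DF_*-\sigma)+DQ_*\big)\\&=\kappa^n\det(q_v^*+O(\kappa))\det\big(\sigma-Df_*+\kappa\mathcal B_*+O(\kappa^2)\big).\end{aligned}\tag{2.1}$$
The small eigenvalues are therefore $-i\lambda_j^*\xi-\beta_j^*\xi^2+O(\xi^3)$. Hence $\beta_j^*>0$ for all $j$.

### Shocks

**Lemma 1.** *Let $i\in\mathcal S$ and $d_i=\lambda_i(u^{i-1})-\lambda_i(u^i)$. There is a profile $U_i^{\rm sh}=(u,v)$ of speed $\sigma_i$ from $M(u^{i-1})$ to $M(u^i)$. With $y=(\lambda_i(u^{i-1})-\lambda_i(u))/d_i$, $y(0)=\frac12$ and $\rho=d_iy'$, it satisfies*
$$\rho=\frac{d_i^2}{2\beta_i^*}\,y(1-y)(1+O(\delta)),\qquad u'=-\rho\,(r_i^*+O(\delta)).\tag{2.2}$$
*The derivatives of $U_i^{\rm sh}$ up to any fixed order, and $v-h(u)$, are $O(\rho)$.*

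*Proof.* We use a center manifold, as in [MP]. By the invertibility assumption, the profile equation is a smooth ODE for $(Z,(Z^{II})')$. It has the first integral $\mathcal J=F^u(U)-\sigma u-B^u(U)U'$.

At $U_*$ and $\sigma=\lambda_i^*$, its characteristic polynomial is a multiple of $\Delta(\cdot,\lambda_i^*)$. There are no nonzero imaginary roots, and zero has multiplicity $n+1$ by (2.1). The center subspace therefore consists of the linearized solutions
$$U=(a+cxr_i^*,\ c\,\Gamma_*r_i^*),\qquad (a,c)\in\mathbb R^{n+1}.$$
On it, $d\mathcal J=(Df_*-\lambda_i^*)a-c\mathcal B_*r_i^*$. Since $\beta_i^*>0$, this map is onto, with kernel spanned by $(r_i^*,0)$. Thus $\ell=\lambda_i(u)$, $\mathcal J$ and $\sigma$ are coordinates on the center manifold with parameter $\sigma$. The flow there is $\ell'=\mathcal V(\ell,\mathcal J,\sigma)$.

Fix $\mathcal J$ and $\sigma$ at their base values, and put $z=\ell-\lambda_i^*$. Then $\mathcal V=O(z^2)$, $U'=(r_i^*,0)\mathcal V+O(z^3)$ and $U''=O(z^3)$. The $v$-equation gives $v-h(u)=\Gamma_*r_i^*\mathcal V+O(z^3)$. The first integral then gives
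$$f(u)-f(u_*)-\lambda_i^*(u-u_*)=\mathcal B_*r_i^*\mathcal V+O(z^3).$$
Applying $l_i^*$ yields $\mathcal V=z^2/(2\beta_i^*)+O(z^3)$.

The two end states lie on the center manifold, and they have the same $\mathcal J$ by the Rankine–Hugoniot condition. For these parameters,
$$\mathcal V=(\ell-\lambda_i(u^{i-1}))(\ell-\lambda_i(u^i))\big(1/(2\beta_i^*)+O(\delta)\big).$$
This gives the profile and (2.2). Every derivative of the profile contains a factor $\mathcal V$, and so does $q(U)$ by the equation. ∎

For $i\in\mathcal S$, set $U_i=(u_i,v_i)=U_i^{\rm sh}(x-\sigma_it-X_i)$ and $e_i=\rho_i=-\partial_x\lambda_i(u_i)$. By (2.2), $e_i\lesssim d_i^2\exp(-cd_i|x-\sigma_it-X_i|)$.

### Rarefactions and contacts

For these waves we choose $u_i$ and set $U_i=(u_i,v_i)=(u_i,\,h(u_i)+\Gamma(u_i)\partial_xu_i)$. Taylor expansion gives
$$\begin{aligned}\mathcal P^u(U_i)&=\partial_tu_i+\partial_xf(u_i)-\partial_x(\mathcal B(u_i)\partial_xu_i)+\partial_xO_2,\\ \mathcal P^v(U_i)&=Dh(u_i)\big(\partial_tu_i+\partial_xf(u_i)\big)+O_2 .\end{aligned}\tag{2.3}$$
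Here $O_k$ denotes a sum of products of derivatives, of total order at least $k$, with smooth bounded coefficients.

For $i\in\mathcal R$, put $d_i=\lambda_i(u^i)-\lambda_i(u^{i-1})$ and $X_i\equiv0$. Solve $\omega_t+\omega\omega_x=0$ with data $\omega_0=\lambda_i(u^{i-1})+\frac{d_i}2(1+\tanh x)$. Let $u_i$ be the point of the rarefaction curve where $\lambda_i=\omega$, and set $e_i=\rho_i=\omega_x$. Along $x=x_0+t\omega_0(x_0)$,
$$\omega_x=\frac{\omega_0'}{1+t\omega_0'},\qquad |\partial_x^k\omega|\lesssim\frac{\omega_0'}{(1+t\omega_0')^3}\quad(k\ge2).$$
So $\omega_x^2$ and $\partial_x^k\omega$, $k\ge2$, are $O(\mu)$ in $L^1\cap L^\infty$. By (2.3), $\|\mathcal P(U_i)\|_{L^1\cap H^2}\lesssim\mu$. The characteristic formula also shows that $u_i-u_i^r(x/t)\to0$ uniformly.

For $i\in\mathcal C$, problem (1.2) has a unique increasing solution [DP]. Integrating the linear equation for $\beta_i\Theta_i'$ gives $|\Theta_i^{(k)}|\lesssim d_i\exp(-6c_1\xi^2)$ for $k\ge1$, with a fixed $c_1>0$. Put
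$$\xi_i=\frac{x-\sigma_it-X_i}{s},\quad G_i=\exp(-c_1\xi_i^2),\quad\theta_i=\Theta_i(\xi_i),\quad \rho_i=\partial_x\theta_i,\quad e_i=\frac{d_i}{s}G_i^4 .$$
Orient $r_i$ so that $\gamma_i'=r_i$ on the segment. There $l_i(\mathcal Br_i-\beta_ir_i)=0$, so we can solve
$$(Df-\sigma_i)z_i(\theta)=\mathcal Br_i-\beta_ir_i,\qquad l_iz_i=0.$$
Set $u_i=\gamma_i(\theta_i)+z_i(\theta_i)\partial_x\theta_i$.

If $X_i$ is frozen, (1.2) and (2.3) give $\mathcal P^u(U_i)=O_3$ and $\mathcal P^v(U_i)=O_2$ in $x$-derivatives of $\theta_i$. Here $|O_k|\lesssim d_is^{-k}G_i^6$. For a moving shift, with $\mathcal D_i=\partial_t+\sigma_i\partial_x$,
$$\partial_xu_i=\rho_i\gamma_i'+O(e_i/s),\qquad \mathcal D_iu_i=O\big(e_i(s^{-1}+|\dot X_i|)\big).\tag{2.4}$$

### The composite wave

Let $\pi_i=v_i-h(u_i)$. Set $e_i=0$ for absent waves, and $e=\sum_ie_i$. In all cases $\int\rho_i\,dx=d_i$ and
$$|\partial_x^{k+1}U_i|+|\partial_x^k\pi_i|\lesssim e_i\quad(k\ge0),\qquad \|e_i\|_{L^1\cap L^\infty}\lesssim d_i\lesssim\delta.\tag{2.5}$$
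Define
$$\bar u=u^0+\sum_i(u_i-u^{i-1}),\qquad \bar v=h(\bar u)+\sum_i\pi_i,\qquad\bar U=(\bar u,\bar v).\tag{2.6}$$

Suppose $X_i(0)=0$ and $|\dot X_i|\lesssim\varepsilon$. Let $3c_0=\min_j(\lambda_{j+1}^*-\lambda_j^*)$, with $c_0=1$ if $n=1$. The intervals $I_i=\{|x-\lambda_i^*t|\le c_0t\}$ are disjoint for $t>0$. The explicit bounds above give $\|e_i\|_{L^1\cap L^\infty(\mathbb R\setminus I_i)}\lesssim\mu$; for shocks, use $d_i\exp(-cd_it)\lesssim\mu$. Therefore $|\bar u-u_i|\lesssim\mu$ on $I_i$, and
$$\iota:=\sum_ie_i\Big(|\bar u-u_i|+\sum_{k\ne i}e_k\Big)\quad\text{satisfies}\quad\|\iota\|_{L^1\cap L^\infty}\lesssim\mu.\tag{2.7}$$
In the same way, for $i\in\mathcal C$ and $k\ne i$,
$$\|G_i(\bar u-u_i)\|_{L^\infty}+\int\big(|\partial_xG_i||\bar u-u_i|+G_ie_k\big)dx\lesssim\mu.\tag{2.8}$$
For two distinct contacts, $\int e_ie_k\,dx\lesssim d_id_k\exp(-ct)$.

The ansatz is additive in the coordinates $(u,v-h(u))$. Every term of $\mathcal P$ contains a derivative or a factor $v-h(u)$. Hence $\mathcal P(\bar U)-\sum_i\mathcal P(U_i)$ and its $x$-derivatives are $O(\iota)$. We conclude that
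$$\mathcal P(\bar U)=-\sum_i\dot X_i\partial_xU_i+R,\qquad \|R^u\|_{L^1}\lesssim\mu,\quad \|R\|_{H^2}\lesssim\mu+\delta s^{-3/2}.\tag{2.9}$$

## 3. Shifts, corrected modes and the bootstrap

Set
$$\Phi=U-\bar U,\quad \phi=u-\bar u,\quad\psi=(v-h(u))-(\bar v-h(\bar u)),\quad\phi_j=l_j(\bar u)\phi .$$
The hypotheses give $\|\Phi(0)\|_{H^2}\lesssim\varepsilon^2+\delta^{1/2}\lesssim\varepsilon^2$.

Write $\langle g\rangle_i=d_i^{-1}\int\rho_ig\,dx$. Each shock and each contact is moved by the mean perturbation of its own characteristic speed:
$$\dot X_i=\langle\Lambda_i\rangle_i,\qquad\Lambda_i=\nabla\lambda_i(\bar u)\cdot\phi,\qquad X_i(0)=0\qquad(i\in\mathcal S\cup\mathcal C).\tag{3.1}$$

We use the standard local theory for (H2) [Ka, Se], applied after subtracting a smooth background. It gives a unique solution with $\Phi\in C_tH^2$ and $\partial_x^3Z^{II}\in L^2_tL^2_x$. This solution continues as long as $\|\Phi\|_{H^2}$ stays small. The right side of (3.1) is continuous in $t$, locally Lipschitz in $X$, and $O(\|\phi\|_{L^\infty})$. So the shifts exist as long as the solution does.

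Put $E=(F^u_vq_v^{-1})_*$ and $b_{jk}=l_j^*\mathcal B_*r_k^*$, and define
$$\eta_j=l_j^*E\psi-\sum_{k\ne j}\frac{b_{jk}}{\lambda_j^*-\lambda_k^*}\,l_k^*\phi .\tag{3.2}$$
Contacts need one more corrector, based on the following fact.

**Lemma 2.** *For $i\in\mathcal C$, the covector $\nu_i=-\frac{d}{d\theta}l_i(\gamma_i(\theta))$ is constant. On the segment, $\nu_i\gamma_i'=0$, $\nu_i(Df-\sigma_i)=\nabla\lambda_i$ and $D^2f[r_i,r_i]=0$.*

*Proof.* Both $\lambda_i$ and $f(u)-\lambda_i(u)u$ are invariant under the flow of $r_i$. Differentiate these invariances with respect to the initial point $\gamma_i(\theta_0)$ in a direction $a$, and apply $l_i(\gamma_i(\theta))$. This gives
$$l_i(\gamma_i(\theta))\,\big(Df(\gamma_i(\theta_0))-\sigma_i\big)a=-(\theta-\theta_0)\,\nabla\lambda_i(\gamma_i(\theta_0))\cdot a .$$
The range of $Df(\gamma_i(\theta_0))-\sigma_i$ is a complement of the constant vector $\gamma_i'$, and $l_i\gamma_i'=1$. So $l_i\circ\gamma_i$ is affine, and the first two identities follow. The third follows by differentiating $Df(\gamma_i)\gamma_i'=\sigma_i\gamma_i'$. ∎

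For $i\in\mathcal C$, define
$$\mathcal K_ig(x)=\int_{-\infty}^x\frac{\theta_i}{d_i}\,g-\int_x^\infty\Big(1-\frac{\theta_i}{d_i}\Big)g .$$
Then
$$\begin{gathered}\partial_x\mathcal K_ig=g,\qquad\mathcal K_ig_x=g-\langle g\rangle_i,\qquad \mathcal D_i\mathcal K_ig=\mathcal K_i\mathcal D_ig+d_i^{-1}\!\int g\,\mathcal D_i\theta_i\,dx,\\ |\mathcal K_ig|\lesssim G_i^{-1}\int G_i|g|\,dx .\end{gathered}\tag{3.3}$$
For the last bound, the kernel at $x'$ is always bounded by $1$, and it is $O(G_i(x'))$ when $|\xi_i(x')|>|\xi_i(x)|$.

Put $\chi_i=-\rho_i\mathcal K_i(\nu_i\phi)$ for $i\in\mathcal C$, and $\chi_j=0$ otherwise. The **corrected modes** are
$$w_j=\phi_j+\partial_x\eta_j+\chi_j,\qquad 1\le j\le n.$$

Fix $T$. Let $\|\cdot\|_{p,q}$ be the norm of $L^p(0,T;L^q(\mathbb R))$, and let $\iint$ be the integral over $(0,T)\times\mathbb R$. Put $m_i=\rho_i$ for $i\in\mathcal S\cup\mathcal R$, and $m_i=s^{-2}G_i$ for $i\in\mathcal C$. Define
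$$N^2=\|\Phi\|_{L^\infty H^2}^2+\|\Phi_x\|_{L^2H^1}^2+\|\psi\|_{2,2}^2+\sum_i\Big(\iint m_i|\phi|^2+d_i\int_0^T\dot X_i^2\Big),$$
$$\mathcal I=\sum_{j\ne k}\iint(w_j^2+e_j)\,w_k^2 .$$

**Proposition 3.** *If $\varepsilon$ is small, $N\le\varepsilon$ and $\mathcal I\le\varepsilon^3$, then, uniformly in $T$,*
$$N^2\lesssim\varepsilon^{5/2},\qquad\mathcal I\lesssim\varepsilon^4,\qquad\int_0^T\dot X_i^2\lesssim\varepsilon^2\quad(i\in\mathcal C).$$

We assume these hypotheses until the end of §7. In particular $|\dot X_i|\lesssim\varepsilon$, so §2 applies. We use two conventions:

* $g\approx g'$ means $\|g-g'\|_{2,2}\lesssim\varepsilon^{3/2}$.
* A function is *negligible* if its $\|\cdot\|_{1,1}$ norm is $O(\varepsilon^{5/2})$.

### Consequences of the bootstrap hypotheses

By (2.5) and (2.9), $\|\mathcal P(\bar U)\|_{L^2H^2}\lesssim\varepsilon^4$. Since $e_i^2\lesssim\delta m_i$, we have $\|e\Phi\|_{2,2}\lesssim\varepsilon^5$. Also $|\eta_x|\lesssim|\Phi_x|+e|\Phi|$.

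Introduce the majorants
$$V=|\phi|+|\eta_x|,\qquad\alpha_i=\frac1s\int G_iV\,dx\quad(i\in\mathcal C),\qquad W=V+\sum_{i\in\mathcal C}\alpha_iG_i .$$
We have $\alpha_i\lesssim\|V\|_{L^\infty}$ and $\alpha_i^2\lesssim s^{-1}\int G_iV^2$. Thus $s\alpha_i^2\lesssim\varepsilon^2$ and $\int_0^Ts^{-1}\alpha_i^2\lesssim\varepsilon^2$. Using $\|g\|_{L^\infty}^2\le2\|g\|_{L^2}\|g_x\|_{L^2}$ and (2.8), we get
$$\|W\|_{\infty,2}+\|W\|_{\infty,\infty}+\|W\|_{4,\infty}\lesssim\varepsilon,\qquad\iint m_iW^2\lesssim\varepsilon^2.\tag{3.4}$$
Consequently $W^3$, $eW$, $\mu W$ and $W|\eta_x|$ are all $\approx0$. By (3.3),
$$|\chi_i|\lesssim d_i\alpha_iG_i^5\lesssim\delta W,\qquad\chi_i^2\lesssim e_i,\qquad|\partial_x\chi_i|\lesssim e_iW.\tag{3.5}$$

Put $W_j=|\phi_j|+|w_j|\lesssim W$ and $W_i^\perp=\sum_{k\ne i}W_k$. Then $W_k^2\lesssim w_k^2+|\eta_x|^2+\chi_k^2$. For $j\ne k$, (3.5) shows that $\iint e_j\chi_k^2$ is $O(\delta^2)$ if $j\notin\mathcal C$, and $O(d_j\delta)$ if $j\in\mathcal C$. Hence $\mathcal I\le\varepsilon^3$ implies
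$$\iint(W_j^2+e_j)W_k^2\lesssim\varepsilon^3\qquad(j\ne k).\tag{3.6}$$
For $i\in\mathcal C$, linear degeneracy gives $|\Lambda_i|\lesssim W_i^\perp$. Therefore
$$d_i\int_0^T\dot X_i^2\lesssim\iint e_i(W_i^\perp)^2\lesssim\sum_{k\ne i}\iint e_iw_k^2+d_i\varepsilon^2\lesssim\varepsilon^3.\tag{3.7}$$

The following functions are negligible.

* **(N1)** $gg'$, whenever $g\approx0$ and $\|g'\|_{2,2}\lesssim\varepsilon$.
* **(N2)** $(\iota+|R^u|+\mu e)W$.
* **(N3)** $e_i(W+|\dot X_i|)(W_i^\perp+\varepsilon W)$, for $i\in\mathcal S\cup\mathcal R$.
* **(N4)** $e_i\big(W_i^\perp+|\dot X_i|+W^2+s^{-1/2}W\big)^2$, for $i\in\mathcal C$.

Indeed, the norm of (N2) is $O(\|\mu\|_{L^{4/3}}\|W\|_{4,\infty})$. The others follow from Cauchy–Schwarz, (3.4), (3.6) and (3.7), using $e_i/s\lesssim\delta m_i$ for contacts.

## 4. The derivative estimate

**Lemma 4.** *We have $\|\Phi_x\|_{L^\infty H^1}\lesssim\varepsilon^{3/2}$. Moreover, $\Phi_{xx}$, $\Phi^v_x$, $\psi_x$ and $\eta_{xx}$ are all $\approx0$.*

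*Proof.* Let $\bar Z=Z(\bar U)$, $Y=Z-\bar Z$ and $y=Y_x$. By the chain rule, $y-DZ_*\Phi_x$ is $O(\varepsilon^2)$ in $L^\infty H^1\cap L^2H^1$.

Write $(\mathsf A,\mathsf B,\mathsf g,\mathsf q)=(A^0)^{-1}(A^1,\hat B,\hat g,\hat Q)$ and $\mathsf L=(A^0_*)^{-1}\hat L$. Then
$$y_t+\mathsf A(Z)y_x-\mathsf B(Z)y_{xx}+\mathsf Ly=H_1+H_2,\tag{4.1}$$
where
$$\begin{aligned}H_1&=\partial_x\big\{\mathsf q(Z)-\mathsf q(\bar Z)+\mathsf LY-(\mathsf A(Z)-\mathsf A(\bar Z))\bar Z_x-DZ(\bar U)\mathcal P(\bar U)\big\}-\mathsf A(Z)_x\,y,\\ H_2&=\partial_x\big\{(\mathsf B(Z)-\mathsf B(\bar Z))\bar Z_{xx}+\mathsf g(Z)[Z_x,Z_x]-\mathsf g(\bar Z)[\bar Z_x,\bar Z_x]\big\}+\mathsf B(Z)_x\,y_x .\end{aligned}$$
Apart from the terms containing $\mathcal P(\bar U)$, each of $H_1$, $\partial_xH_1$ and $H_2$ is pointwise $O(\varepsilon|y|+\varepsilon|y_x|+e|Y|)$. Hence
$$\|H_1\|_{L^2H^1}+\|H_2\|_{2,2}\lesssim\varepsilon^2,\qquad H_2^I=0.$$

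Test (4.1) with $A^0(Z)y-\partial_x(A^0(Z)y_x)$, after the usual mollification. Put $D=\|y_x^{II}\|_{L^2H^1}$. There are three kinds of error.

* Terms containing $Z_x$ or $Z-Z_*$ contribute $O(\varepsilon^3+\varepsilon^2D)$. They include all convection terms, because $A^1$ is symmetric.
* Since $|Z_t|\lesssim\varepsilon+|y_x^{II}|$, the terms containing $\partial_tA^0$ contribute at most $C\varepsilon^3+C\|y_x^{II}\|_{2,\infty}\|y\|_{L^\infty H^1}\|y\|_{L^2H^1}\lesssim\varepsilon^3+\varepsilon^2D$.
* The term $H_1$ contributes $O(\varepsilon^3)$. Since $A^0$ is block diagonal, $H_2$ contributes $O(\varepsilon^3+\varepsilon^2D)$.

Absorbing $\varepsilon^2D$, we obtain
$$\|y\|_{L^\infty H^1}^2+D^2+\|\hat Ly\|_{L^2H^1}^2\lesssim\varepsilon^3.\tag{4.2}$$

Now (4.1) gives $A^0_*y_t+A^1_*y_x\approx0$. Apply $K$ and pair with $y_x$. By skew-symmetry, the first term is $\frac12\frac d{dt}\int KA^0_*y\cdot y_x$. Hence
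$$\iint KA^1_*y_x\cdot y_x\lesssim\varepsilon^3+\varepsilon^{3/2}\|y_x\|_{2,2}.$$
Adding the $\hat B_*$ and $\hat L$ terms controlled by (4.2) gives $y_x\approx0$.

Finally, $\hat L\,DZ_*=-A^0_*DZ_*\operatorname{diag}(0,q_v^*)$. So $\hat Ly\approx0$ implies $\Phi_x^v\approx0$. The remaining claims follow from the chain rule and $Dh_*=0$. ∎

## 5. A local energy identity for each mode

**Lemma 5.** *For each $j$,*
$$\partial_t\frac{w_j^2}2+\partial_x\Big(a_j\frac{w_j^2}2+w_jg_j\Big)=S_j,\qquad S_j=-\beta_j^*(\partial_xw_j)^2+P_j+\text{negligible}.\tag{5.1}$$
*Here $g_j\approx-\beta_j^*\partial_xw_j$ and $a_j=\lambda_j^*+O(\varepsilon)$, with $a_j=\lambda_j(\bar u)$ if $j\in\mathcal C$. The term $P_j$ is*
$$P_j=\begin{cases}\frac12\rho_jw_j^2-\dot X_j\rho_jw_j,&j\in\mathcal S,\\-\frac12\rho_jw_j^2,&j\in\mathcal R,\\0,&\text{otherwise.}\end{cases}$$

*Proof.* Unstarred eigenvalues and eigenvectors are evaluated at $\bar u$. For $i\in\mathcal C$, put
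$$\tau_i=|\bar u-\gamma_i(\theta_i)|\lesssim e_i+|\bar u-u_i|.$$

**Step 1: scalar equations.** Subtract (2.9) from (1.1). Since $q$ is a smooth matrix times $v-h(u)$, we have $q(U)-q(\bar U)\approx q_v^*\psi$. Lemma 4 then gives
$$\phi_t+Df_*\phi_x\approx0,\qquad\psi_t\approx q_v^*(\psi-\Gamma_*\phi_x).\tag{5.2}$$
The exact equation for $\phi$ is
$$\phi_t+\mathcal F_x=\sum_i\dot X_i\partial_xu_i-R^u,\tag{5.3}$$
where $\mathcal F=F^u(U)-F^u(\bar U)-B^u(U)U_x+B^u(\bar U)\bar U_x$.

Put $\mathcal F'=\mathcal F-f(u)+f(\bar u)$. By Lemma 4 and (5.2),
$$\mathcal F'\approx(F^u_v)_*\psi-(B^uDM)_*\phi_x\approx-\mathcal B_*\phi_x+E\psi_t,\qquad\|\mathcal F'\|_{2,2}\lesssim\varepsilon.$$
Also $(\partial_t+\lambda_j^*\partial_x)l_k^*\phi\approx(\lambda_j^*-\lambda_k^*)l_k^*\phi_x$. So definition (3.2) gives
$$l_j\mathcal F'\approx-\beta_j^*l_j^*\phi_x+\partial_t\eta_j+\lambda_j\partial_x\eta_j .$$
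By Lemma 4 and (3.5),
$$\partial_xw_j\approx l_j^*\phi_x.\tag{5.4}$$

Next put $c_{jk}=\frac12l_jD^2f(\bar u)[r_k,r_k]$. By (3.6) and $W^3\approx0$,
$$l_j(f(u)-f(\bar u))\approx\lambda_j\phi_j+\sum_kc_{jk}\phi_k^2 .$$
The coefficient $c_{jj}=\frac12\nabla\lambda_j\cdot r_j$ equals $\frac12$ for $j\in\mathcal S\cup\mathcal R$ and $0$ for $j\in\mathcal C$. If $j\notin\mathcal C$, then $\phi_j^2\approx w_j^2$. If $j\in\mathcal C$, then (2.8) and (3.5) give $|(\lambda_j-\sigma_j)\chi_j|\lesssim(e_j+\mu)W\approx0$.

Apply $l_j$ to (5.3), and add $\mathcal D_j\chi_j$ to both sides; this term is zero unless $j\in\mathcal C$. We obtain the exact equation
$$\partial_tw_j+\partial_x\Big(\lambda_jw_j+c_{jj}w_j^2+\sum_{k\ne j}c_{jk}\phi_k^2+g_j\Big)=\sum_i\Sigma_{ji}+\mathcal D_j\chi_j-l_jR^u,\tag{5.5}$$
where $g_j\approx-\beta_j^*\partial_xw_j$ and
$$\Sigma_{ji}=Dl_j[\partial_tu_i]\,\phi+Dl_j[\partial_xu_i]\,\mathcal F+\dot X_i\,l_j\partial_xu_i .$$

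**Step 2: the flux terms.** Multiplying (5.5) by $w_j$ gives the left side of (5.1), with $a_j=\lambda_j+\frac43c_{jj}w_j$, and
$$\begin{aligned}S_j={}&g_j\partial_xw_j-\tfrac12(\partial_x\lambda_j)w_j^2-\tfrac13(\partial_xc_{jj})w_j^3-w_j\sum_{k\ne j}\partial_x(c_{jk}\phi_k^2)\\&-w_jl_jR^u+w_j\Big(\sum_i\Sigma_{ji}+\mathcal D_j\chi_j\Big).\end{aligned}$$
By (N1), the first term is $-\beta_j^*(\partial_xw_j)^2$ plus a negligible function. The fourth term is negligible by (N1), since $w_j\phi_k\approx0$. The fifth is negligible by (N2).

In the second and third terms, a wave $i\ne j$ contributes $O(e_iw_j^2)$, which is negligible. If the $j$-wave is present, then $c_{jj}$ is constant, and the contribution of this wave to $\partial_x\lambda_j$ is
$$-\rho_j(1+O(\delta))\ \ (j\in\mathcal S),\qquad\rho_j(1+O(\delta))\ \ (j\in\mathcal R),\qquad O\big(e_j(\tau_j+s^{-1})\big)\ \ (j\in\mathcal C).$$
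By (N2)–(N4), this produces the terms $\pm\frac12\rho_jw_j^2$ of $P_j$, up to negligible functions.

**Step 3: sources from shocks and rarefactions.** Let $i\in\mathcal S\cup\mathcal R$. Then $\partial_tu_i=-(\lambda_i+O(\varepsilon))\partial_xu_i$ and $(Df(\bar u)-\lambda_i)\phi=O(W_i^\perp)$. Hence
$$\Sigma_{ji}=\dot X_i\,l_j\partial_xu_i+O\big(e_i(W_i^\perp+\varepsilon W+|\mathcal F'|)\big).$$
By (2.2), (N1) and (N3), $w_j\Sigma_{ji}$ is negligible, except for the term $-\dot X_j\rho_jw_j$ when $i=j\in\mathcal S$.

**Step 4: sources from contacts.** Let $i\in\mathcal C$, and put
$$\Upsilon=(\tau_i+s^{-1})(W+|\dot X_i|)+W(W_i^\perp+|\dot X_i|+W^2)+|\mathcal F'|+\mu .$$
By (N1), (N2) and (N4), $e_iW\Upsilon$ is negligible. Lemma 2 gives $D^2f(\bar u)[r_i,r_i]=O(\tau_i)$, so
$$\mathcal F-\sigma_i\phi=(Df(\bar u)-\lambda_i)\phi+O(\Upsilon).\tag{5.6}$$
Rewrite the source as
$$\Sigma_{ji}=Dl_j[\mathcal D_iu_i]\,\phi+Dl_j[\partial_xu_i](\mathcal F-\sigma_i\phi)+\dot X_i\,l_j\partial_xu_i .$$
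By (2.4) and (5.6), $|\Sigma_{ji}|\lesssim e_i(W_i^\perp+|\dot X_i|+\Upsilon)$. For $j\ne i$ we have $|w_j|\le W_i^\perp$, so $w_j\Sigma_{ji}$ is negligible by (N4).

For $j=i$, put $J=\nu_i(\mathcal F-\sigma_i\phi)$. Lemma 2, (2.4) and (5.6) give
$$J=\Lambda_i+O(\Upsilon),\qquad\Sigma_{ii}=\rho_i(\dot X_i-J)+O(e_i\Upsilon).\tag{5.7}$$
The corrector $\chi_i$ cancels the leading term. Indeed, by (5.3) the function $\zeta=\nu_i\phi$ satisfies
$$\mathcal D_i\zeta+J_x=\varsigma:=\nu_i\Big(\sum_k\dot X_k\partial_xu_k-R^u\Big).$$
Since $\nu_i\gamma_i'=0$, estimates (2.4), (2.8) and (2.9) give $\int G_i|\varsigma|\,dx\lesssim\mu+s^{-1}|\dot X_i|$. By (3.3),
$$\mathcal D_i\chi_i=\rho_i(J-\langle J\rangle_i)-\rho_i\mathcal K_i\varsigma-(\mathcal D_i\rho_i)\mathcal K_i\zeta-\frac{\rho_i}{d_i}\int\zeta\,\mathcal D_i\theta_i\,dx .$$
The last three terms are $O(e_i\Upsilon)$, by (3.3) and the bounds
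$$|\mathcal K_i\zeta|\lesssim s\alpha_iG_i^{-1},\qquad|\mathcal D_i\partial_x^k\theta_i|\lesssim d_is^{-k-1}(s^{-1}+|\dot X_i|)G_i^6\quad(k=0,1).$$
Using (3.1) and (5.7), we arrive at
$$\Sigma_{ii}+\mathcal D_i\chi_i=\rho_i\langle\Lambda_i-J\rangle_i+O(e_i\Upsilon).$$
Finally, $\langle|w_i|\rangle_i\lesssim\alpha_i$ and $\alpha_i\rho_i\lesssim e_iW$. Therefore
$$|\langle\Lambda_i-J\rangle_i|\int\rho_i|w_i|\,dx\lesssim\alpha_i\int\rho_i\Upsilon\,dx\lesssim\int e_iW\Upsilon\,dx .$$
So $w_i(\Sigma_{ii}+\mathcal D_i\chi_i)$ is negligible. ∎

## 6. Transversality

**Lemma 6.** *Let $p,\tilde p\ge0$ satisfy*
$$p_t+(ap+b)_x=S,\qquad\tilde p_t+(\tilde a\tilde p+\tilde b)_x=\tilde S,$$
*with fluxes vanishing at infinity and $\tilde a-a\ge c_0$. Then*
$$c_0\iint p\tilde p\le\big(\|p\|_{\infty,1}+\|S\|_{1,1}\big)\big(\|\tilde p\|_{\infty,1}+\|\tilde S\|_{1,1}\big)+\iint\big(|b|\tilde p+|\tilde b|p\big).$$

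*Proof.* The nonnegative functional $\mathcal Q(t)=\int p(x)\int_{-\infty}^x\tilde p(x')\,dx'\,dx$ satisfies
$$\mathcal Q'\le\int\big((a-\tilde a)p\tilde p+b\tilde p-\tilde bp\big)dx+\|S\|_{L^1}\|\tilde p\|_{L^1}+\|\tilde S\|_{L^1}\|p\|_{L^1}.$$
Integrate in time. ∎

Put
$$\mathcal E_j=\|w_j\|_{\infty,2}^2+\|g_j\|_{2,2}^2+\|S_j\|_{1,1}.$$
By Lemma 5, (5.4), (3.4) and $N\le\varepsilon$, we have $\mathcal E_j\lesssim\varepsilon^2$.

**Two modes.** Apply Lemma 6 to (5.1) for two indices $j<k$. Since $|w_jg_j|w_k^2\lesssim\varepsilon|g_j||w_jw_k|$, and likewise with $j$ and $k$ exchanged,
$$\|w_jw_k\|_{2,2}^2\lesssim\varepsilon^4+\varepsilon^2\|w_jw_k\|_{2,2}.$$
Hence $\iint w_j^2w_k^2\lesssim\varepsilon^4$.

**A wave and a mode.** Let $p_i=\rho_i/d_i$ for $i\in\mathcal S\cup\mathcal R$, and $p_i=G_i/s$ for $i\in\mathcal C$. Then $\|p_i\|_{L^1\cap L^\infty}\lesssim1$, $e_i\le d_ip_i$ and $m_i\le p_i$.

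Each $p_i$ solves a continuity equation without source. The velocity is $\sigma_i+\dot X_i$ for a shock, $\omega$ for a rarefaction, and $\sigma_i+\dot X_i+\xi_i/(2s)$ for a contact. In the last case, put into $b$ the part of the flux $\xi_ip_i/(2s)$ where $|\xi_i|>c_0s$. In all cases we then have $|a-\lambda_i^*|\le c_0$ and $|b|\lesssim\exp(-ct)$.

For $k\ne i$, Lemma 6 gives $\iint p_iw_k^2\lesssim\mathcal E_k+\iint p_i|w_kg_k|$. By Young's inequality,
$$\iint p_iw_k^2\lesssim\mathcal E_k\qquad(k\ne i).\tag{6.1}$$
In particular, $\iint e_iw_k^2\lesssim d_i\varepsilon^2$. This proves $\mathcal I\lesssim\varepsilon^4$. Inserted in (3.7), it also proves $\int_0^T\dot X_i^2\lesssim\varepsilon^2$ for $i\in\mathcal C$.

## 7. End of the proof of Proposition 3

**Shocks and rarefactions.** We use the Poincaré inequality of [KV]:
$$\int_0^1\Big|g-\int_0^1g\Big|^2dy\le\frac12\int_0^1y(1-y)|g'|^2dy .$$
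For $j\in\mathcal S$, apply it to $w_j$ in the variable $y$ of Lemma 1. By (2.2),
$$\int\rho_jw_j^2\,dx\le d_j\langle w_j\rangle_j^2+\beta_j^*(1+C\delta)\|\partial_xw_j\|_{L^2}^2.\tag{7.1}$$
Since $\Lambda_j=w_j+O(W_j^\perp+|\eta_x|)$, estimate (3.6) gives
$$d_j\int_0^T|\dot X_j-\langle w_j\rangle_j|^2\,dt\lesssim\varepsilon^3.\tag{7.2}$$
By (7.1) and Young's inequality, for small $\varepsilon$,
$$\int P_j\,dx\le\tfrac34\beta_j^*\|\partial_xw_j\|_{L^2}^2-\tfrac14d_j\langle w_j\rangle_j^2+d_j|\dot X_j-\langle w_j\rangle_j|^2 .$$
The first term is absorbed by the dissipation, because the same constant $\beta_j^*$ appears in (2.2) and (5.1).

For $j\notin\mathcal S$ we have $P_j\le0$. Integrate (5.1) for every $j$, and then use (7.1) and (7.2) again. This gives
$$\sum_j\big(\|w_j\|_{\infty,2}^2+\|\partial_xw_j\|_{2,2}^2\big)+\sum_{j\in\mathcal S\cup\mathcal R}\Big(\iint\rho_jw_j^2+d_j\int_0^T\dot X_j^2\Big)\lesssim\varepsilon^{5/2}.\tag{7.3}$$
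Consequently $\mathcal E_j\lesssim\varepsilon^{5/2}$ for all $j$, and (6.1) improves to
$$\iint m_iw_k^2\lesssim\varepsilon^{5/2}\qquad(k\ne i).\tag{7.4}$$

**Contacts.** Let $i\in\mathcal C$, and drop the index on $G,\xi,w,g,X,\tau$. We have
$$G_t+(\sigma_i+\dot X)G_x=c_1s^{-2}\xi^2G,\qquad|G_x|=2c_1s^{-1}|\xi|G,\qquad a_i=\sigma_i+O(\tau).$$
Testing (5.1) with $G$ therefore gives
$$\iint s^{-2}\xi^2Gw^2\lesssim\mathcal E_i+\iint|G_x|\big(|wg|+|\dot X|w^2+\tau w^2\big).$$
We bound the three terms on the right in turn.

* The term with $wg$ is absorbed by Young's inequality, at a cost $O(\mathcal E_i)$.
* Since $\int|G_x|\,dx=2$, the next term is at most $2\|\dot X\|_{L^2}\|w\|_{4,\infty}^2\lesssim\varepsilon^3$.
* By (2.8), the last term is $O\big(\iint s^{-1}e_iW^2+\|\mu\|_{L^2}\|W\|_{4,\infty}^2\big)=O(\varepsilon^3)$.

Next, integrating $\partial_x(s\xi Gw^2)$ in $x$ and using Young's inequality gives
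$$s^{-2}\int Gw^2\,dx\lesssim s^{-2}\int\xi^2Gw^2\,dx+\|w_x\|_{L^2}^2 .$$
Together with (7.3), these estimates yield
$$\iint m_iw_i^2\lesssim\varepsilon^{5/2}\qquad(i\in\mathcal C).\tag{7.5}$$

**Return to $\Phi$.** By (5.4), (7.3) and Lemma 4,
$$\|\Phi_x\|_{2,2}+\|\eta_x\|_{2,2}+\|\eta_x\|_{\infty,2}\lesssim\varepsilon^{5/4}.$$
The matrix $\exp(tq_v^*)$ decays exponentially by (H1). Duhamel's formula in (5.2) thus gives $\|\psi\|_{\infty,2}+\|\psi\|_{2,2}\lesssim\varepsilon^{5/4}$.

Finally, $|\phi|\lesssim\sum_j|w_j|+|\eta_x|+\delta W$. So (7.3)–(7.5) bound $\|\phi\|_{\infty,2}^2$ and every $\iint m_i|\phi|^2$ by $C\varepsilon^{5/2}$. With Lemma 4 and (3.7), we obtain $N^2\lesssim\varepsilon^{5/2}$. This proves Proposition 3. ∎

## 8. Proof of the theorem

The quantities $N$ and $\mathcal I$ are continuous in $T$. At $T=0$ we have $N\lesssim\varepsilon^2$ and $\mathcal I=0$. For small $\varepsilon$, Proposition 3 strictly improves both of its hypotheses. Hence the solution is global, and all the estimates hold with $T=\infty$.

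The functions $\Phi_x$, $\Phi_{xx}$ and $\Phi_t$ lie in $L^2((0,\infty)\times\mathbb R)$. So $\|\Phi_x\|_{L^2}^2$ and its derivative $-2\int\Phi_{xx}\cdot\Phi_t\,dx$ are both integrable in time. It follows that $\|\Phi_x\|_{L^2}\to0$. Therefore $\|\Phi\|_{L^\infty}\to0$, and $\dot X_i\to0$ by (3.1).

It remains to compare $\bar U$ with the wave in (1.3). The function $\bar U-M(u^0)-\sum_i(U_i-M(u^{i-1}))$ vanishes at $x=-\infty$ and has $x$-derivative $O(\iota)$. By (2.7), it is $O(\mu)$ uniformly.

For shocks, $U_i=U_i^\infty$. For rarefactions, $U_i-U_i^\infty\to0$ uniformly by §2. For contacts, $\dot X_i\in L^2(0,\infty)$ gives $X_i(t)=o(\sqrt t)$, so again $U_i-U_i^\infty\to0$ uniformly. This proves (1.3). ∎
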